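# Convergence to stationary measures for the ASEP seen from a second class particle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the asymmetric simple exclusion process on $\mathbb Z$ in the frame of a single second class particle, for every asymmetry. We prove that the extremal stationary measures are exactly the shock measures $\Psi_{\lambda,\mu}$, $0\le\lambda\le\mu\le1$. We also identify the long-time limit from every initial configuration with asymptotic densities, including rarefaction fans. For $0<\lambda=\mu<1$ the limit is one layer of a pair of random walks conditioned softly never to intersect.

A similar limit appears in work of Das and Serio on the half-space log-gamma polymer, where a two-layer Gibbs property determines the law near a marked point. For general initial data no such property is available at finite times. We show that it emerges in the limit.

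## 1. Introduction

### 1.1. The model and main results

Fix $q\in[0,1)$ and put $p=1/(1-q)$. Each site of $\mathbb Z$ carries a hole $0$, a second class particle $*$, or a particle $1$. Order these letters by $0<*<1$. Neighbouring letters $ab$ exchange places at rate $p$ if $a>b$, and at rate $pq$ if $a<b$. Exactly one site $Q_t$ carries $*$, and $Q_0=0$.

Let $\omega_t(x)$ be the letter at $Q_t+x$. Then $\omega_t$ is a Markov process on
$$\Omega=\{\omega:\ \omega(0)=*,\ \omega(x)\in\{0,1\}\text{ for }x\ne0\},$$
which we give the product topology. We say that $\omega$ has *densities* $(\lambda,\mu)$ if
$$\frac1n\sum_{x=1}^n\omega(-x)\to\lambda,\qquad \frac1n\sum_{x=1}^n\omega(x)\to\mu .$$
The measures $\Psi_{\lambda,\mu}$ below are defined in Section 1.1.1.

**Theorem 1.1.** *Suppose that $\omega_0$, which may be random, almost surely has densities $(\rho_-,\rho_+)$.*

*(a) If $\rho_-\le\rho_+$, the law of $\omega_t$ converges weakly to $\Psi_{\rho_-,\rho_+}$ as $t\to\infty$.*

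*(b) Suppose $\rho_->\rho_+$, and let $t_n\to\infty$ be such that $Q_{t_n}/t_n$ converges in law to $v$. Then $(Q_{t_n}/t_n,\omega_{t_n})$ converges in law to $(v,\omega)$. Given $v$, the law of $\omega$ is $\Psi_{\rho,\rho}$, where $\rho$ is the point of $[\rho_+,\rho_-]$ nearest to $(1-v)/2$.*

**Theorem 1.2.** *The extremal stationary measures of $\omega_t$ are exactly the $\Psi_{\lambda,\mu}$ with $0\le\lambda\le\mu\le1$. Every stationary measure is a mixture of them. So is every limit point, as $t\to\infty$, of the law of $\omega_t$ from an arbitrary initial condition.*

For example, take step initial data $\cdots11{*}00\cdots$. Then $Q_t/t$ converges in law to a uniform variable on $[-1,1]$ by [FGM, Theorem 2.1]. Hence the law of $\omega_t$ converges to $\int_0^1\Psi_{\rho,\rho}\,d\rho$.

#### 1.1.1. Description of the limiting distribution

For $0\le\lambda\le\mu\le1$ set
$$c_1=\lambda\mu,\quad c_0=(1-\lambda)(1-\mu),\quad c_*=0,\quad \kappa_+=\mu(1-\lambda),\quad\kappa_-=\lambda(1-\mu).$$
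If $\lambda=\mu\in\{0,1\}$, let $\Psi_{\lambda,\mu}$ be the point mass on the empty or full configuration. Otherwise $\kappa_+>0$, and we proceed as follows.

Define matrices on $\mathbb Z_{\ge0}$ by their nonzero entries
$$U(k,k+1)=1,\qquad D(k,k-1)=1-q^k,\qquad R(k,k)=q^k,$$
with $0^0=1$. Put
$$M_1=c_1+\kappa_-U,\qquad M_0=c_0+\kappa_+D,\qquad M_2=\kappa_+R .$$
Their sum is a stochastic matrix with reversible measure $\pi(k)=(\kappa_-/\kappa_+)^k/(q;q)_k$, where $(q;q)_k=\prod_{i=1}^k(1-q^i)$.

This chain is the gap between two walks with Bernoulli$(\lambda)$ and Bernoulli$(\mu)$ steps. The walks interact softly: a step that would reduce the gap from $k$ to $k-1$ is suppressed with probability $q^k$. The index $2$ records a suppression.

Let $\zeta\in\{0,1,2\}^{\mathbb Z}$ have $\zeta(0)=2$ and marginals
$$\mathbb P\big(\zeta(x)=z_x,\ -m\le x\le n\big)=\frac{\pi M_{z_{-m}}\cdots M_{z_n}\mathbf 1}{\pi M_2\mathbf 1}.$$
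The gap is recurrent, so $\zeta$ has infinitely many $2$'s on both sides. Number them by $\mathbb Z$, giving number $0$ to the one at the origin.

Independently, choose $\beta\in\Omega$ among the sequences equal to $0$ far to the left and $1$ far to the right. Its probability is proportional to $q^{\operatorname{inv}(\beta)}$, where $\operatorname{inv}(\beta)=\#\{i<j:\beta(i)>\beta(j)\}$. These weights have the finite sum $\sum_{a,b\ge0}q^{a+b+ab}/((q;q)_a(q;q)_b)$. Replace the $j$th letter $2$ of $\zeta$ by $\beta(j)$. The resulting law on $\Omega$ is $\Psi_{\lambda,\mu}$.

There is a second description when $q\kappa_+<\kappa_-$, which includes $0<\lambda=\mu<1$. Put $N_1=c_1+\kappa_+U$ and $N_0=c_0+\kappa_-D$. Let $V$ solve $(N_0+N_1)V=V$ with $V(0)=1$. By Corollary 5.3, the letters to the right of $*$ are emitted by a Markov chain that moves from $k$ to $k'$ and emits $a$ with probability
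$$N_a(k,k')\,\frac{V(k')}{V(k)}. \tag{1.1}$$
Its initial law is proportional to $(q\kappa_+/\kappa_-)^kV(k)^2/(q;q)_k$. This is the Doob transform of two walks that are killed with probability $q^k$ when their gap drops from $k$. It is the counterpart of the limiting chain in [DS], with the second class particle in place of the wall.

The process $\omega_t$ is the standard microscopic description of a shock; see [L99, Part III]. Ferrari, Kipnis and Saada [FKS] and Ferrari [F92] constructed stationary measures for $\lambda<\mu$. The labelling by $\beta$ comes from this line of work. Explicit formulas were found in [DJLS, FFK] for $q=0$, and by Derrida, Lebowitz and Speer [DLS] for general $q$. The matrices $M_i$ express the two-species queue of Martin [M]; see also [PEM]. Thus the measures themselves are not new.

Much is known about the position $Q_t$; see [F92, R, FGM, ACG] and the recent paper [BD]. Less is known about the configuration around it. The closest result is due to Martin, Sly and Zhang [MSZ]. For $q=0$ they proved ergodicity of $\Psi_{\rho,\rho}$ and convergence to it from Bernoulli initial data, using last passage percolation. That representation is unavailable for $q>0$.

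Theorem 1.1 covers all $q$ and all initial configurations with densities. We know of no earlier proof of Theorem 1.2, even for $q=0$. It is the analogue in this frame of Liggett's classification in the fixed frame [L76] and Ferrari's for a tagged particle [F86]. A related classification for half-space last passage percolation was recently obtained in [DSY].

### 1.2. Proof ideas

Das and Serio [DS] embed a free energy profile in a Gibbsian line ensemble. Separation of the curves reduces its law near the wall to that of two softly non-intersecting walks. They then show that this local law forgets the distant boundary data. Our proof has a loosely similar outline, with two main ingredients.

(a) *An asymptotic Gibbs property.* Every stationary measure is a limit of measures $g\,\Psi$ whose densities $g$ are almost invariant under local rearrangements of letters (Proposition 4.2).

(b) *Independence of distant data.* A measure with this property is determined by its two densities (Proposition 5.1, Lemma 5.2 and Section 6).

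#### 1.2.1. The asymptotic Gibbs property

We show that a stationary measure has arbitrarily small relative entropy per site with respect to a suitable $\Psi$. Here we use that the two layers stop interacting once their gap is large. A boundary flux inequality, in the spirit of Holley and Stroock [HS], then gives (a). Our lower bound on entropy through a logarithmic Sobolev inequality follows an idea of Kosygina [K].

#### 1.2.2. Identification of the limit

The two-layer weights satisfy the quadratic relations of [DLS], which compare an exchange of letters with a deletion. We transfer these relations to an arbitrary stationary measure by evaluating $g$ on configurations with extra letters inserted. This produces a family of stationary measures. Their masses are currents across $*$, which hydrodynamics determines. The recursion of [DLS] then determines every cylinder probability.

Finally, limit points of the law of $\omega_t$ are stationary, by the time change of Mountford [Mo] and Ramírez and Varadhan [RV]. We find their densities by iterating a quantitative hydrodynamic estimate from scale $t$ down to a fixed scale.

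### 1.3. Extension to other models

The argument uses attractiveness, a strictly concave flux, and positive weights satisfying quadratic relations. It may therefore apply to finitely many second class particles, or to the stochastic six-vertex model. We make no claim about these cases.

**Organization.** Section 2 collects the properties of $\Psi$ and states the hydrodynamic estimate. Section 3 controls densities near $Q_t$. Sections 4 and 5 develop (a) and (b), and Section 6 proves the main theorems. The hydrodynamic estimate is proved in Section 7. Constants $C,c>0$ depend only on $q$ unless stated otherwise.

## 2. Preliminary results

### 2.1. Words and exchange families

Let $\omega^x$ be obtained from $\omega$ by exchanging the letters at $x$ and $x+1$ and recentering at $*$. Let $r_x(\omega)\in\{0,pq,p\}$ be the rate of this exchange, and write $g^x(\omega)=g(\omega^x)$. The generator is
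$$\mathcal Lg=\sum_xr_x(g^x-g).$$
As for a tagged particle [L99, Part III], finite speed of propagation shows that the process is Feller and that cylinder functions form a core. So $\nu$ is stationary if and only if $\int\mathcal Lg\,d\nu=0$ for all cylinder functions $g$.

A *word* is a finite string of letters with exactly one $*$. We identify it with the corresponding cylinder set. Thus $\nu(*)$ is the mass of $\nu$, and
$$\nu(W)=\nu(0W)+\nu(1W)=\nu(W0)+\nu(W1). \tag{2.1}$$

Let $e_0,e_1$ be the basis of $\mathbb Z^2$. For $n=(n_0,n_1)$ write $c^n=c_0^{n_0}c_1^{n_1}$. An *exchange family* is a collection $(\nu_n)_{n\in\mathbb Z_{\ge0}^2}$ of finite measures such that, for every word $XabY$ with $a>b$,
$$\nu_n(XabY)-q\nu_n(XbaY)=(1-q)\big[\nu_{n+e_a}(XbY)+\nu_{n+e_b}(XaY)\big]. \tag{2.2}$$
A term with index $e_*$ is omitted.

**Lemma 2.1.** *Every member of an exchange family is stationary.*

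*Proof.* It suffices to test against words $W$ that neither begin nor end with $*$. Fix $i,j\in\{0,1\}$. For each position $l$ of $iWj$, with letter $a$, define
$$\Theta_l=\pm\,\nu_{n+e_a}(iWj\text{ with position }l\text{ deleted}).$$
The sign is $+$ for $a=1$ and $-$ for $a=0$. Put $\Theta_l=0$ for $a=*$.

By (2.2) and $p(1-q)=1$, the net flow into $iWj$ through the pair $(l,l+1)$ is $\Theta_{l+1}-\Theta_l$. This also holds when the two letters are equal, as both quantities vanish. Hence $\int\mathcal L\mathbf 1_W\,d\nu_n=\sum_{i,j}(\Theta_{\rm last}-\Theta_{\rm first})$. By (2.1), each of the two sums equals $\nu_{n+e_1}(W)-\nu_{n+e_0}(W)$. ∎

### 2.2. The two-layer measures and their properties

We will use the following observation twice. Suppose $k_i$ follows a walk $S_i$ with steps in $\{-1,0,1\}$, except that a down step from $k$ is suppressed with probability $q^k$. With probability at least $1-nq^{\sqrt n}$, none of the first $n$ steps is suppressed at height $\sqrt n$ or more. On that event,
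$$\max_{i\le n}k_i\le k_0+\sqrt n+1+\max_{i\le j\le n}(S_j-S_i). \tag{2.3}$$

**Lemma 2.2.** *Let $\Psi=\Psi_{\lambda,\mu}$.*

*(a) For every word $XabY$ with $a>b$,*
$$\Psi(XabY)-q\Psi(XbaY)=(1-q)\big[c_a\Psi(XbY)+c_b\Psi(XaY)\big]. \tag{2.4}$$
*Thus $(c^n\Psi)_n$ is an exchange family, and $\Psi$ is stationary.*

*(b) For $a\in\{0,1\}$ and every word $XY$, we have $\Psi(XaY)\ge c_a\Psi(XY)$.*

*(c) $\Psi$-almost every configuration has densities $(\lambda,\mu)$.*

*Proof.* All claims are immediate for the two point masses. Otherwise let $\mathfrak b$ be the law of $\beta$. Then
$$\Psi(W)=\frac1{\pi M_2\mathbf 1}\sum_z(\pi M_z\mathbf 1)\,\mathfrak b(W_z). \tag{2.5}$$
Here $z$ is obtained from $W$ by replacing $*$ and any subset of the other letters by $2$. The matrix $M_z$ is the corresponding product, and $W_z$ is the word formed by the replaced letters.

We have $UD-qDU=1-q$, $UR=qRU$, $RD=qDR$ and $\kappa_+\kappa_-=c_0c_1$. Therefore
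$$\begin{aligned}M_1M_0-qM_0M_1&=(1-q)(c_1M_0+c_0M_1),\\ M_1M_2-qM_2M_1&=(1-q)c_1M_2,\\ M_2M_0-qM_0M_2&=(1-q)c_0M_2 .\end{aligned}$$
Expand the left side of (2.4) by (2.5), matching terms in which the same letters are replaced. If neither $a$ nor $b$ is replaced, use the first identity. If only $b$ is replaced, use the second, and if only $a$ is replaced, use the third. These give exactly the terms on the right side. If both are replaced, the contribution vanishes because $\mathfrak b(\cdots ab\cdots)=q\,\mathfrak b(\cdots ba\cdots)$. This proves (a).

For (b), keep the terms in which the inserted letter is not replaced, and use $M_a\ge c_aI$ entrywise.

For (c), read $\zeta$ to the right of the origin. Its $1$'s are independent with density $\lambda$. The underlying walk has drift $\lambda-\mu\le0$, so (2.3) and Borel–Cantelli give $k_n=o(n)$. The number of suppressed steps is therefore $(\mu-\lambda)n+o(n)$. All but finitely many of these become $1$'s, giving density $\mu$.

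To the left of the origin the chain uses the time reversals with respect to $\pi$,
$$M_1^\dagger=c_1+\kappa_+D,\qquad M_0^\dagger=c_0+\kappa_-U,\qquad M_2^\dagger=M_2 .$$
The same argument, with $0$ and $1$ interchanged, gives hole density $1-\lambda$. ∎

For a measure $\nu$, let $\nu_L(\omega)$ denote the mass of the word $\omega(-L)\cdots\omega(L)$.

**Lemma 2.3.** *Let $0<\lambda'\le\mu'<1$ and $\Psi'=\Psi_{\lambda',\mu'}$. If $\omega$ has densities $(\lambda,\mu)$ with $\lambda\le\lambda'$ and $\mu\ge\mu'$, then*
$$\Psi'_L(\omega)\ge e^{-o(L)}\prod_{x=1}^L\lambda'^{\,\omega(-x)}(1-\lambda')^{1-\omega(-x)}\mu'^{\,\omega(x)}(1-\mu')^{1-\omega(x)} .$$

*Proof.* Restrict to the event $\operatorname{inv}(\beta)=0$, and require the gap to be zero at the origin and at both ends of the window. Up to a positive constant, the weight is a product of a left factor and a right factor. The left factor is $(A_{\omega(-L)}\cdots A_{\omega(-1)})(0,0)$, where
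$$\begin{aligned}A_1&=M_1=\lambda'\big(\mu'+(1-\mu')U\big),\\ A_0&=M_0+M_2=(1-\lambda')\big(1-\mu'+\mu'(D+R)\big).\end{aligned}$$
It equals the required Bernoulli weight times the probability that the following chain, started at $0$, ends at $0$. At a letter $1$ it steps up with probability $1-\mu'$. At a letter $0$ it steps down with probability $\mu'(1-q^k)$.

Since $\lambda\le\mu'$, the mean increment of the underlying walk over any subinterval is at most $o(L)$, uniformly in the subinterval. By (2.3), the chain stays below $\varepsilon L$ with probability tending to one.

During the last $2\varepsilon L/(1-\lambda)$ steps, force it to stay put at each $1$, and to step down at each $0$ while it is positive. For large $L$ these steps contain at least $\varepsilon L$ zeros, so the chain ends at $0$. Each forced step has probability at least $\mu'(1-q)$. Since $\varepsilon$ is arbitrary, the probability of ending at $0$ is $e^{-o(L)}$.

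Time reversal turns the right factor into the same expression, with $0$ and $1$ interchanged and $(\lambda',\mu')$ replaced by $(1-\mu',1-\lambda')$. ∎

### 2.3. The height function

Let $h(t,x)-h(t,x-1)$ equal $-1$ if site $x$ carries $1$, and $+1$ otherwise. Set $h(0,0)=0$. The value $h(t,x)$ increases by $2$ when a particle jumps from $x$ to $x+1$, and decreases by $2$ at the reverse jump. Interpolate linearly in $x$.

Let $w(v)=(1+v^2)/2$ for $|v|\le1$, and $w(v)=|v|$ otherwise. For $1$-Lipschitz $f$ define
$$\mathcal S_Tf(y)=\min_x\Big\{f(x)+Tw\Big(\frac{y-x}T\Big)\Big\}.$$
Let $f^-$ agree with $f$ on $(-\infty,0]$ and have slope $+1$ elsewhere. Let $f^+$ agree with $f$ on $[0,\infty)$ and have slope $-1$ elsewhere. Then $\mathcal S_Tf^-$ and $\mathcal S_Tf^+$ are the above minimum restricted to $x\le0$ and $x\ge0$ respectively.

**Theorem 2.4.** *There are $C_0\ge2$ and $C$ such that, for every deterministic initial configuration, every $z\in\mathbb Z$ and every $T\ge1$, the following hold with probability at least $1-CT^{-10}$. Here $f=h(0,\cdot)$.*

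1. *$|Q_T|\le C_0T$.*
2. *$|h(T,y)-\mathcal S_Tf(y)|\le T^{5/6}$ for $|y-z|\le T^2$.*
3. *$|h(T,y)-\mathcal S_Tf^-(y)|\le T^{5/6}$ for $-T^2\le y\le Q_T$, and $|h(T,y)-\mathcal S_Tf^+(y)|\le T^{5/6}$ for $Q_T\le y\le T^2$.*

The proof is given in Section 7.

## 3. Densities near the second class particle

Suppose the initial configuration has densities $(\rho_-,\rho_+)$, and put $\sigma_\pm=1-2\rho_\pm$. Let $\ell_\sigma(y)=\sigma y+(1-\sigma^2)/2$, the tangent to $w$ at $\sigma$. The functions $T^{-1}\mathcal S_Tf^\mp(T\,\cdot)$ converge locally uniformly to
$$u^-(y)=\begin{cases}\ell_{\sigma_-}(y),&y\le\sigma_-,\\ w(y),&y\ge\sigma_-,\end{cases}\qquad u^+(y)=\begin{cases}w(y),&y\le\sigma_+,\\ \ell_{\sigma_+}(y),&y\ge\sigma_+.\end{cases}$$
Likewise $T^{-1}\mathcal S_Tf(T\,\cdot)\to u:=\min(u^-,u^+)$. If $\rho_-\ge\rho_+$, then $u$ is $C^1$, and $u'(y)$ is the point of $[\sigma_-,\sigma_+]$ nearest to $y$. If $\rho_-\le\rho_+$, then $u=\min(\ell_{\sigma_-},\ell_{\sigma_+})$.

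Let $J_1(t)$ be the number of exchanges $1*\to*1$ up to time $t$, minus the number of reverse exchanges. Define $J_0(t)$ in the same way from $*0\to0*$. Then
$$Q_t=J_0(t)-J_1(t),\qquad h(t,Q_t)=J_0(t)+J_1(t). \tag{3.1}$$

**Lemma 3.1.** *Suppose $\rho_-\le\rho_+$, and these are not both $0$ or both $1$. Then, in $L^1$,*
$$J_1(t)/t\to\rho_-\rho_+,\qquad J_0(t)/t\to(1-\rho_-)(1-\rho_+).$$
*If $\rho_-=\rho_+=0$, then $J_1(t)/t\to0$ in $L^1$ and $\liminf\mathbb EJ_0(t)/t\ge1$.*

*Proof.* By Theorem 2.4, both $u^-(Q_t/t)$ and $u^+(Q_t/t)$ differ from $h(t,Q_t)/t$ by $o(1)$ in probability. In the first case $u^-=u^+$ only at $(\sigma_-+\sigma_+)/2$, where their value is $(1+\sigma_-\sigma_+)/2$. In the second case $u^-(y)=y$ and $u^+=w$, so they agree exactly on $[1,\infty)$. Now use (3.1). Uniform integrability holds because $|J_i|$ is bounded by a Poisson process. ∎

Write $\nabla_af(x)=(f(x+a)-f(x))/a$. Call $f$ *$(I,a)$-regular* on an interval if $\nabla_af(x)\in I$ whenever $[x,x+a]$ lies in that interval.

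Since $w'$ is $1$-Lipschitz, $\mathcal S_Tf(y)-y^2/(2T)$ is concave. The minimum defining $\mathcal S_Tf(y)$ is attained at some $x$ with $|x-y|\le T$. For any minimizer $x$, comparison with $x\pm a$ gives
$$\nabla_af(x-a)-\frac a{2T}\le w'\Big(\frac{y-x}T\Big)\le\nabla_af(x)+\frac a{2T}. \tag{3.2}$$
The middle term equals $(\mathcal S_Tf)'(y)$ wherever that derivative exists.

**Lemma 3.2.** *Let $C_1=C_0+3$, $0<a\le T$, $a'>0$ and $\varepsilon=a/(2T)+2T^{5/6}/a'$. Write $I^\varepsilon$ for the $\varepsilon$-neighbourhood of an interval $I$. Each of the following holds with probability at least $1-CT^{-10}$.*

*(i) If $f=h(0,\cdot)$ is $(I,a)$-regular within distance $C_1T$ of $z\in\mathbb Z$, then $h(T,\cdot)$ is $(I^\varepsilon,a')$-regular within distance $T$ of $z+Q_T$.*

*(ii) Suppose $f$ is $(I_-,a)$-regular on $[-C_1T,0]$ and $(I_+,a)$-regular on $[0,C_1T]$. Suppose also that $\inf I_--\sup I_+\ge\gamma>0$ and $a+T^{5/6}\le c\gamma^2T$. Then $h(T,\cdot)$ is $(I_-^\varepsilon,a')$-regular on $[Q_T-T,Q_T]$ and $(I_+^\varepsilon,a')$-regular on $[Q_T,Q_T+T]$.*

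*Proof.* Work on the event of Theorem 2.4. Part (i) follows directly from (3.2).

For (ii), by symmetry consider $y\in[Q_T,Q_T+T]$. Choose a minimizer $x\in[0,\max(0,y+T)]$ for $\mathcal S_Tf^+(y)$. If $x\ge a$, then (3.2), applied to $f^+$, puts the slope within $a/(2T)$ of $I_+$. So it suffices to rule out $x<a$.

In that case the upper bound in (3.2) still gives $w'((y-x)/T)\le\sup I_++a/(2T)$. Choose a positive multiple $b$ of $a$ with $|b-\gamma T/2|\le a$. Then $f(-b)\le f(0)-b\inf I_-$. Using $-b$ as a competitor gives
$$\mathcal S_Tf(y)\le\mathcal S_Tf^+(y)-\gamma b+\frac{b^2}{2T}+Ca\le\mathcal S_Tf^+(y)-\tfrac38\gamma^2T+Ca .$$
But both $\mathcal S_Tf(y)$ and $\mathcal S_Tf^+(y)$ lie within $T^{5/6}$ of $h(T,y)$. This is a contradiction when $c$ is small. ∎

Let $\phi_t(x)=h(t,Q_t+x)-h(t,Q_t)$, which is a function of $\omega_t$.

**Proposition 3.3.** *Let the initial configuration have densities $(\rho_-,\rho_+)$. There are $C,K_0$, depending only on $q,\rho_\pm$, such that for $K\ge K_0$,*
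$$\limsup_{t\to\infty}\mathbb E\,|\nabla_K\phi_t(x_t)-\sigma|\le CK^{-1/20}$$
*in each of the following cases.*

*(a) $\rho_-\ge\rho_+$, $x_t\in\{-K,0\}$, and $\sigma=u'(Q_t/t)$.*

*(b) $\rho_-<\rho_+$, and $(x_t,\sigma)$ is $(-K,\sigma_-)$ or $(0,\sigma_+)$.*

*(c) $\rho_-\le\rho_+$, not both $0$ or both $1$; the integers $x_t$ satisfy $x_t/t\to\theta\ne0$; and $\sigma=\sigma_{\operatorname{sign}\theta}$.*

*Proof.* Put $T_j=t^{(19/20)^j}$ for $j\ge1$. Let $m$ be the last index with $T_m\ge K$, and put $T_0=t-\sum_{j=1}^mT_j=t-o(t)$. We run the process for the successive durations $T_0,\dots,T_m$. In (a) and (b) we follow the point $Q_s$. In (c) we follow $Q_s+x_t$.

**Step 1.** If concave functions converge, their derivatives converge locally uniformly wherever the limit is $C^1$. Apply this to the rescaled $\mathcal S_{T_0}f$ after subtracting $y^2/2$. Note that $T_0^{5/6}=o(T_2)$ and $T_1=o(T_0)$.

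Fix $\delta>0$. With probability tending to one, Theorem 2.4 shows that $h(T_0,\cdot)$ is $([\sigma-\delta,\sigma+\delta],T_2)$-regular within distance $C_1T_1$ of the followed point. In (a) we use $\sigma=u'(Q_{T_0}/T_0)$, which differs from $u'(Q_t/t)$ by $o(1)$ in probability. In (c), Lemma 3.1 locates the followed point.

In (b), use $\mathcal S_{T_0}f^\pm$ instead. By Lemma 3.1, $Q_{T_0}/T_0$ converges to a point strictly between $\sigma_+$ and $\sigma_-$. We obtain regularity with slopes within $\delta$ of $\sigma_-$ on the left of $Q_{T_0}$, and within $\delta$ of $\sigma_+$ on its right.

**Step 2.** For $j=1,\dots,m$, condition on the past and apply Lemma 3.2 with
$$T=T_j,\qquad a=T_{j+1},\qquad a'=T_{j+2}.$$
Use part (ii) in case (b), and part (i) otherwise. For large $K$ we have $T_j\ge C_1T_{j+1}$, so each application supplies the regularity needed by the next.

The $j$th application enlarges the intervals by at most $3T_j^{-1/20}$. The total enlargement is at most $CK^{-1/20}$, and the total failure probability is at most $CK^{-10}$. For small $\delta$ and large $K$, the two intervals in (b) therefore stay separated as (ii) requires.

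At time $t$ we have regularity at scale $T_{m+2}<K^{19/20}$ within distance $T_m\ge K$ of the followed point. Adding these increments determines $\nabla_K\phi_t(x_t)$ up to $\delta+CK^{-1/20}$. Let $\delta\downarrow0$. ∎

**Proposition 3.4.** *Under any stationary measure, $\omega$ almost surely has densities $(\lambda,\mu)$, possibly random, with $\lambda\le\mu$.*

*Proof.* Let $\phi$ be the centered height function of $\omega$. Apply Theorem 2.4 with $T=r^{11/10}$ and use stationarity. With probability at least $1-Cr^{-10}$, the function $\phi$ is within $Cr^{11/12}$ of a concave function on $[-2r,2r]$. By Borel–Cantelli this holds for all large $r=2^j$. For such $r$ and $r\le x\le2r$,
$$\frac{\phi(2r)}{2r}-Cr^{-1/12}\le\frac{\phi(x)}x\le\frac{\phi(r)}r+Cr^{-1/12}.$$
The errors are summable in $j$, so $\phi(x)/x$ converges as $x\to\infty$. The same argument applies as $x\to-\infty$. Finally, $\phi(r)+\phi(-r)\le Cr^{11/12}$ gives $\lambda\le\mu$. ∎

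## 4. An asymptotic Gibbs property

Throughout this section $\nu$ is a stationary probability measure with deterministic densities $(\lambda,\mu)$, not both $0$ or both $1$. Write $H$ for relative entropy.

Call $x$ *interior* if $\{x,x+1\}\subset[-L,L]\setminus\{0\}$. The only other exchanges that affect the window $[-L,L]$ have $x\in\{-L-1,-1,0,L\}$. We call these *exceptional*.

**Proposition 4.1.** *For every $\varepsilon>0$ there are $0<\lambda'\le\mu'<1$ such that $\Psi'=\Psi_{\lambda',\mu'}$ satisfies*
$$\limsup_{L\to\infty}L^{-1}H(\nu_L\mid\Psi'_L)\le\varepsilon .$$

*Proof.* **Step 1.** We first prove that, uniformly in $L$,
$$\sum_{x\text{ interior}}\ \sum_\omega\Big(\sqrt{\nu_L(\omega^x)}-\sqrt{\nu_L(\omega)}\Big)^2\le C, \tag{4.1}$$
where $\omega$ ranges over configurations of the window. This step uses only stationarity. We may assume $\nu_L>0$, by adding a small multiple of $\Psi_{1/2,1/2}$ and then letting it vanish. Stationarity gives
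$$0=\sum_x\int r_x\log\frac{\nu_L(\omega^x)}{\nu_L(\omega)}\,d\nu .$$

For an exceptional $x$, use $\log y\le y$. The word $\omega^x|_{[-L,L]}$ is a four-to-one function of $\omega|_{[-L-1,L+1]}$, so this term is at most $4p$.

For an interior $x$, use $\log y\le2(\sqrt y-1)$. The term is at most
$$-\sum_\omega r_x(\omega)\Big(\sqrt{\nu_L(\omega^x)}-\sqrt{\nu_L(\omega)}\Big)^2+\int\big(\omega(x+1)-\omega(x)\big)\,d\nu .$$
The last integrals telescope. Also $r_x(\omega)+r_x(\omega^x)\ge p$ whenever $\omega^x\ne\omega$. This proves (4.1).

**Step 2.** Let $s(\rho)$ be the entropy of a Bernoulli$(\rho)$ variable, and let $\operatorname{Ent}(\nu_L)$ be the Shannon entropy of $\nu_L$. We show that
$$\liminf_{L\to\infty}L^{-1}\operatorname{Ent}(\nu_L)\ge s(\lambda)+s(\mu). \tag{4.2}$$
Fix $K$. Since $\operatorname{Ent}(\nu_L)$ is nondecreasing in $L$, we may take $L$ to be a multiple of $K$. Divide each side of the window into blocks of length $K$. Let $n_B$ be the number of particles in block $B$, and let $\bar\nu_L$ be the average of $\nu_L$ over permutations within blocks.

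With all $n_B$ fixed, the configurations form a product of finite connected graphs under adjacent exchanges. The uniform measure on each factor satisfies a logarithmic Sobolev inequality with constant depending only on $K$. This inequality tensorizes [DSC]. Thus (4.1) gives $H(\nu_L\mid\bar\nu_L)\le C(K)$, and
$$\operatorname{Ent}(\nu_L)=\operatorname{Ent}(\bar\nu_L)-H(\nu_L\mid\bar\nu_L)\ge\sum_B\int\log\binom K{n_B}\,d\nu-C(K).$$

Start the process from $\nu$ and apply Proposition 3.3(c) at time $t=L$. Integrate over $\omega_0$ and $\theta\in(0,1)$ using the reverse Fatou lemma. The average of $\int|n_B/K-\mu|\,d\nu$ over the right blocks then has limit superior at most $CK^{-1/20}$. The same holds on the left with $\lambda$. Since $\log\binom Kn\ge Ks(n/K)-\log(K+1)$, letting $K\to\infty$ proves (4.2).

**Step 3.** Take $\lambda'=\max(\lambda,\delta)$ and $\mu'=\min(\mu,1-\delta)$. For small $\delta>0$ we have $0<\lambda'\le\mu'<1$. Lemma 2.2(b) bounds $-L^{-1}\log\Psi'_L$ by a constant depending on $\lambda',\mu'$. So Lemma 2.3, the reverse Fatou lemma and (4.2) give
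$$\limsup_{L\to\infty}L^{-1}H(\nu_L\mid\Psi'_L)\le H(\operatorname{Ber}\lambda\mid\operatorname{Ber}\lambda')+H(\operatorname{Ber}\mu\mid\operatorname{Ber}\mu').$$
The right side tends to zero with $\delta$. ∎

**Proposition 4.2.** *There are measures $\Psi^j=\Psi_{\lambda_j,\mu_j}$ with $0<\lambda_j\le\mu_j<1$, and positive cylinder functions $g_j$ with $\int g_j\,d\Psi^j=1$, such that $g_j\Psi^j\to\nu$ weakly and*
$$\int r_x\,|g_j^x-g_j|\,d\Psi^j\longrightarrow0\qquad\text{for every }x\in\mathbb Z. \tag{4.3}$$

*Proof.* Choose $\Psi^j$ by Proposition 4.1 with $\varepsilon=1/j$, and put $\nu^j=(1-1/j)\nu+\Psi^j/j$. By convexity, $H_L:=H(\nu^j_L\mid\Psi^j_L)$ has $\limsup H_L/L\le1/j$. Choose $L\ge j$ with $H_{L+1}-H_L\le2/j$, and set
$$g=g_j=\nu^j_L/\Psi^j_L,\qquad G=\nu^j_{L+1}/\Psi^j_{L+1}.$$
The measure $g_j\Psi^j$ agrees with $\nu^j$ on $[-L,L]$, so it converges to $\nu$.

Let $\Phi(a,b)=a\log(a/b)-a+b$, which is at least $(\sqrt a-\sqrt b)^2$. Subtract the identity $\int\mathcal L\log g\,d\nu^j=0$ from $\int\mathcal Lg\,d\Psi^j=0$. The result is
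$$\sum_{x\text{ interior}}\int r_x\Phi(g,g^x)\,d\Psi^j+\sum_{x\text{ exceptional}}\int r_x\Phi(G,g^x)\,d\Psi^j=\sum_{x\text{ exceptional}}\int r_x\Phi(G,g)\,d\Psi^j .$$
Since $\int\Phi(G,g)\,d\Psi^j=H_{L+1}-H_L$, the right side is at most $8p/j$.

Now use $|a-b|\le(\sqrt a-\sqrt b)^2+2\sqrt a\,|\sqrt a-\sqrt b|$ and Cauchy–Schwarz. This proves (4.3) for $x\ne-1,0$, since such an $x$ is interior for large $j$. It also gives $\int|G-g|\,d\Psi^j\to0$, and $\int r_x|G-g^x|\,d\Psi^j\to0$ for $x=-1,0$. The triangle inequality finishes the proof. ∎

## 5. From the Gibbs property to the local law

**Proposition 5.1.** *Let $\nu$ be as in Section 4. There is an exchange family with $\nu_{(0,0)}=\nu$, all of whose members are concentrated on configurations with densities $(\lambda,\mu)$.*

*Proof.* Take $g_j$ and $\Psi^j$ from Proposition 4.2. The constants $c_a$ and $c^n$ below are those of $\Psi^j$.

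An *insertion of type $n$* is a map $\iota:\Omega\to\Omega$ that inserts $n_0$ zeros and $n_1$ ones at prescribed places relative to $*$, pushing the other letters outward. Lemma 2.2(b) gives, for nonnegative cylinder functions $F$,
$$c^n\int F\circ\iota\,d\Psi^j\le\int F\,d\Psi^j . \tag{5.1}$$

**Step 1.** If $\iota$ and $\iota'$ have the same type, we claim that
$$c^n\int|g_j\circ\iota-g_j\circ\iota'|\,d\Psi^j\longrightarrow0. \tag{5.2}$$
They are joined by a finite chain of insertions, each obtained from the previous one by exchanging an inserted letter with a neighbour. It suffices to treat one such exchange. There are then fixed $x,x'$ such that, for every $\omega$, one of the following holds:

- $\iota\omega=\iota'\omega$;
- $\iota'\omega=(\iota\omega)^x$ and $r_x(\iota\omega)=p$;
- $\iota\omega=(\iota'\omega)^{x'}$ and $r_{x'}(\iota'\omega)=p$.

Thus (5.2) follows from (5.1) and (4.3).

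By (5.1) the measures $c^n(g_j\circ\iota)\Psi^j$ have mass at most one. Pass to a subsequence along which they converge for every $n$, and call the limits $\nu_n$. By (5.2), $\nu_n$ does not depend on the choice of $\iota$.

For a cylinder set $A$, the image $\iota A$ is a cylinder set. Applying (5.1) to $g_j\mathbf 1_{\iota A}$ gives $\nu_n(A)\le\nu(\iota A)$. This inequality extends to Borel sets. Insertions preserve densities, so $\nu_n$ has the asserted support.

**Step 2.** We verify (2.2). Let $Z$ be a string of $n_0$ zeros and $n_1$ ones. Below, $X'$ and $Y'$ range over binary strings of a fixed length, depending on $j$, that is large enough to determine $g_j$. By Step 1, for every word $W$,
$$\nu_n(W)=\lim_jc^n\sum_{X',Y'}\Psi^j(X'WY')\,g_j(X'WZY').$$

Use this formula for $W=XabY$ and $W=XbaY$. In the expression for $q\nu_n(XbaY)$, replace $g_j(X'XbaYZY')$ by $g_j(X'XabYZY')$. By (2.4) and Lemma 2.2(b),
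$$c^nq\,\Psi^j(X'XbaYY')\le\Psi^j(X'XabYZY').$$
So the error made by the replacement is bounded by an integral in (4.3), and it vanishes. Applying (2.4) again, the left side of (2.2) equals
$$(1-q)\lim_jc^n\sum_{X',Y'}\big[c_a\Psi^j(X'XbYY')+c_b\Psi^j(X'XaYY')\big]\,g_j(X'XabYZY').$$
In the first term, the argument of $g_j$ arises by an insertion of type $n+e_a$. In the second it arises by one of type $n+e_b$. Step 1 identifies the limit with the right side of (2.2). ∎

**Lemma 5.2.** *Fix $0\le\lambda\le\mu\le1$, with corresponding constants $c^n$. If an exchange family has $\nu_n(*)=c^n$ for all $n$, then $\nu_n=c^n\Psi_{\lambda,\mu}$ for all $n$.*

*Proof.* Put $\delta_n=\nu_n-c^n\Psi_{\lambda,\mu}$. All $\delta_n$ vanish on the word of length one. Suppose they all vanish on words of length $r$. On words of length $r+1$, (2.2) then reads $\delta_n(XabY)=q\,\delta_n(XbaY)$. So it suffices to consider the sorted words. Let $y_i=\delta_n(0^i{*}1^{r-i})$ for $0\le i\le r$.

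Apply (2.1) to $0^i{*}1^{r-1-i}$, first on the right and then on the left. This gives
$$y_i+q^{r-i}y_{i+1}=0,\qquad y_{i+1}+q^{i+1}y_i=0\qquad(0\le i<r).$$
The determinant is $1-q^{r+1}\ne0$. Hence every $y_i$ vanishes. ∎

**Corollary 5.3.** *If $q\kappa_+<\kappa_-$, the description (1.1) holds.*

*Proof.* The increments $\Delta_k=V(k+1)-V(k)$ satisfy $\Delta_0=\kappa_-/\kappa_+$ and
$$\kappa_+\Delta_k=\kappa_-\big(\Delta_{k-1}+q^kV(k-1)\big).$$
They are nonnegative. They are also bounded, because $\kappa_-\le\kappa_+$ and $\prod_k(1+kq^k)<\infty$. Thus $1\le V(k)\le C(k+1)$.

The matrix $N_0+N_1$ is reversible with respect to $(\kappa_+/\kappa_-)^k/(q;q)_k$. Hence the row vector $\widehat V(k)=(\kappa_+/\kappa_-)^kV(k)/(q;q)_k$ is invariant for it. Put $N_*=R$. Our assumption gives $\widehat VRV<\infty$, so
$$W\mapsto\frac{\widehat VN_WV}{\widehat VRV}$$
defines a probability measure, where $N_W$ is the product along $W$. The matrix identities in the proof of Lemma 2.2 also hold for $N_1,N_*,N_0$. This measure therefore satisfies (2.4), and it equals $\Psi_{\lambda,\mu}$ by Lemma 5.2. Its marginal on the right is (1.1). ∎

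## 6. Proof of the main theorems

We first show that limit points are stationary, by adapting [Mo, RV] to the moving frame.

**Lemma 6.1.** *For every cylinder set $A$ and $\tau>0$, uniformly in the initial configuration,*
$$\mathbb P(\omega_{t+\tau}\in A)-\mathbb P(\omega_t\in A)\longrightarrow0\qquad(t\to\infty).$$

*Proof.* Construct $\omega_t$ using Poisson clocks of rates $p$ and $pq$ attached to the bonds of the moving frame. Fix a large $m$. For $0\le s\le t$ put
$$a(s)=\frac{\tau}{(m+t-s)\log(1+t/m)},\qquad\varrho(s)=m+32p(t-s).$$
Then $\int_0^ta=\tau$, and $a\le1$ for large $t$.

Let $\omega'$ be the process with all rates multiplied by $1+a(s)$. Thus $\omega'_t$ has the law of $\omega_{t+\tau}$. Let $\omega''$ use the additional rings only on bonds inside $[-\varrho(s),\varrho(s)]$. The relative entropy of its clocks with respect to the original ones is at most
$$C\int_0^t\varrho(s)a(s)^2\,ds\le\frac{C\tau^2}{\log(1+t/m)}.$$
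By Pinsker's inequality, the laws of $\omega''_t$ and $\omega_t$ are $o(1)$ apart in total variation.

It remains to compare $\omega'$ and $\omega''$. Track a radius of agreement, initially $\lfloor\varrho(0)\rfloor$ and always capped by $\lfloor\varrho(s)\rfloor$. Reduce it by one at each ring on the two bonds adjacent to $*$, or on the two bonds leaving the agreement interval. No other ring can destroy agreement.

These rings are dominated by a Poisson process $\mathcal N$ of rate $16p$. The final radius is at least
$$m-1-\sup_{s\le t}\big(\mathcal N(s,t]-32p(t-s)\big).$$
It exceeds $m/2$ except with probability $Ce^{-cm}$. Let $t\to\infty$, and then $m\to\infty$. ∎

*Proof of Theorem 1.2.* Let $\nu$ be a stationary probability measure. By Proposition 3.4 its densities exist and satisfy $\lambda\le\mu$. They are conserved, since $h(t,x)-h(0,x)=o(|x|)$ almost surely for fixed $t$. So $\psi(\lambda,\mu)\nu$ is stationary for every bounded measurable $\psi\ge0$. Testing against the countably many words shows that the conditional measures given $(\lambda,\mu)$ are almost all stationary. We may therefore assume that the densities are deterministic.

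Suppose first that they are not both $0$ or both $1$. Take the family $(\nu_n)$ from Proposition 5.1. Each member is stationary by Lemma 2.1. Integrating over initial data distributed as $\nu_n$ and using (2.2) gives
$$\begin{aligned}t^{-1}\mathbb E_{\nu_n}J_1(t)&=p\nu_n(1*)-pq\,\nu_n(*1)=\nu_{n+e_1}(*),\\ t^{-1}\mathbb E_{\nu_n}J_0(t)&=p\nu_n(*0)-pq\,\nu_n(0*)=\nu_{n+e_0}(*).\end{aligned}$$
Let $t\to\infty$ and use Lemma 3.1. We obtain $\nu_{n+e_a}(*)=c_a\nu_n(*)$ for $a=0,1$, where $c_a$ now corresponds to $(\lambda,\mu)$. Thus $\nu_n(*)=c^n$, and Lemma 5.2 gives $\nu=\Psi_{\lambda,\mu}$.

If $\lambda=\mu=0$, Lemma 3.1 gives $\nu(1*)=q\nu(*1)$ and
$$1\le p\nu(*0)-pq\,\nu(0*)=1-(1+q)\nu(*1).$$
Hence $\nu(*1)=\nu(1*)=0$. From any configuration containing a particle, there is positive probability that a particle is adjacent to $*$ at time one. So $\nu$ is the point mass on the empty configuration. The case $\lambda=\mu=1$ follows by reflecting space and interchanging particles and holes.

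Thus every stationary measure is a mixture of the $\Psi_{\lambda,\mu}$. Each of these is the only stationary probability measure with its densities, so it is extremal. The last assertion follows from Lemma 6.1 and the Feller property. ∎

*Proof of Theorem 1.1.* Since $\Omega$ is compact, it suffices to identify limit points. By Theorem 1.2, any limit point $\nu$ of the law of $\omega_t$ is a mixture of the $\Psi_{\lambda,\mu}$.

The quantities $\nabla_K\phi(-K)$ and $\nabla_K\phi(0)$ are cylinder functions, so the bounds of Proposition 3.3 pass to $\nu$. For random $\omega_0$, first condition on $\omega_0$ and use the reverse Fatou lemma.

In case (a), letting $K\to\infty$ shows that the densities equal $(\rho_-,\rho_+)$ almost surely. Hence $\nu=\Psi_{\rho_-,\rho_+}$.

In case (b), take a joint limit point $(v,\omega)$. Proposition 3.3(a) shows that both densities of $\omega$ equal $(1-u'(v))/2$, which is the stated value $\rho$. Given $\rho$, the law of $\omega$ is therefore $\Psi_{\rho,\rho}$. Theorem 2.4 also gives $u^-(v)=u^+(v)$. It follows that $v=1-2\rho$ when $0<\rho<1$, so conditioning on $v$ is then the same as conditioning on $\rho$. When $\rho\in\{0,1\}$ the conditional law is a point mass. This proves (b). ∎

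## 7. Quantitative hydrodynamics

We now prove Theorem 2.4. For $q=0$ there is an exact variational formula for the height [S]. For $q>0$ an approximate one appears in [ACH], and quantitative hydrodynamic bounds appear in [ACG]. We give a direct proof, uniform over all initial data.

Attach to each $x\in\mathbb Z$ an up clock of rate $p$ and a down clock of rate $pq$. When they ring, they perform respectively
$$h(x)\leftarrow\min\{h(x-1),h(x+1)\}+1,\qquad h(x)\leftarrow\max\{h(x-1),h(x+1)\}-1 .$$
This couples all solutions. The coupling commutes with adding constants, and it preserves both the order of heights and the order of particle configurations. The second class particle is the discrepancy between two configurations that differ at one site.

By finite speed of propagation there is $C_0\ge2$ with the following property, outside an event of probability $Ce^{-T}$. The value $h(T,y)$ is determined by the initial data and clocks within distance $C_0T$ of $y$, and $|Q_T|\le C_0T$.

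We call an event *overwhelmingly likely* if its probability is at least $1-C_bT^{-b}$ for every $b$, uniformly in the initial data. We may assume that $T$ is large.

### 7.1. Separation by a second class particle

The next lemma uses the label process of Balázs and Seppäläinen [BS].

**Lemma 7.1.** *Let $h$ start from $f$, and let $Q_t$ be the discrepancy created by flipping site $x_0$. Let $h^<$ start from $f$ on $x<x_0$, continued with slope $+1$. Let $h^\ge$ start from $f$ on $x\ge x_0$, continued to the left with slope $-1$. For every integer $m\ge1$, with probability at least $1-2pq^m$,*
$$0\le(h^<-h)(T,x)\le2m\ \text{ for }x<Q_T,\qquad 0\le(h^\ge-h)(T,x)\le2m\ \text{ for }x\ge Q_T .$$

*Proof.* By reflection it suffices to treat $h^<$. The lower bound is monotonicity.

Let $\eta^0\le\eta^1$ be the configurations in which $x_0$ is initially empty and occupied, respectively. Normalize their heights $h^0,h^1$ to agree with $h$ to the left of $x_0$. Then all three agree to the left of $Q_t$ at all times. The configuration $\xi$ of $h^<$ satisfies $\xi\le\eta^0$.

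Call a site *marked* if $\xi=0$ and $\eta^1=1$ there. The function $(h^<-h^1)/2$ is nonnegative and nondecreasing, with a unit step at each marked site. Label a marked site $x$ by the value of this function at $x-1$. Marks keep their labels as they move.

The site $Q_t$ is marked. Let $\Lambda_t$ be its label, so that $\Lambda_0=0$. The label changes only when $Q_t$ is adjacent to another mark. It then increases by one at rate $pq$ if that mark is on the right, and decreases by one at rate $p$ if it is on the left.

Rings between two adjacent marks do not affect $(\xi,\eta^1)$. We may therefore replace them by independent clocks attached to the label pairs $\{k,k+1\}$, without changing the law of the triple. Conditionally on $(\xi,\eta^1)$, the label is a walk on $\mathbb Z_{\ge0}$ whose edges are open at deterministic times.

The weights $q^k$ satisfy detailed balance across each edge and dominate the initial law. Thus $\mathbb P(\Lambda_T=k)\le q^k$, and $\mathbb P(\Lambda_T\ge m)\le pq^m$. Finally, $(h^<-h)(T,x)\le2\Lambda_T$ for $x<Q_T$. ∎

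### 7.2. The variational formula

Let $h_x$ be the solution started from $|\cdot-x|$.

**Lemma 7.2.** *For deterministic $f$ and $y\in\mathbb Z$, the following are overwhelmingly likely:*
$$\Big|h(T,y)-\min_{|x-y|\le C_0T}\{f(x)+h_x(T,y)\}\Big|\le C\log^3T,$$
$$|h(T,y)-\mathbb Eh(T,y)|\le T^{3/5}.$$

*Proof.* Monotonicity gives $h\le f(x)+h_x$ for every $x$.

For an integer interval $I$, let $h_I$ start from $f$ on $I$, continued with slope $-1$ on the left and $+1$ on the right. For $I_0=\{x:|x-y|\le C_0T\}$, finite speed of propagation gives $h(T,y)=h_{I_0}(T,y)$.

If $I$ is split into adjacent intervals $I'$ and $I''$, Lemma 7.1 with $m=\lceil\log^2T\rceil$ gives
$$h_I(T,y)\ge\min\{h_{I'}(T,y),h_{I''}(T,y)\}-2m .$$
Bisect $I_0$ down to single points. There are $O(T)$ splittings and the depth is $O(\log T)$. This proves the first estimate.

For the second, turn off the clocks outside $I_0$. This changes $h(T,y)$ with probability at most $Ce^{-T}$. It changes the mean by $O(1)$, since $|h(T,y)-f(y)|$ is at most twice the number of rings at $y$.

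Divide time into $\lceil T\rceil$ slices of length at most one. Let $R_i$ be the largest number of rings at a site of $I_0$ in slice $i$. Then $\|R_i\|_b\le C_b\log T$. Resampling that slice changes the heights at its end by at most $2(R_i+R_i')$, where $R_i'$ is the resampled value. By monotonicity the same bound holds at time $T$.

So the Doob martingale of $h(T,y)$ has increments of $L^b$ norm at most $C_b\log T$. Burkholder's inequality gives $\|h(T,y)-\mathbb Eh(T,y)\|_b\le C_b\sqrt T\log T$. Markov's inequality finishes the proof. ∎

*Proof of Theorem 2.4.* Put $w_T(y)=\mathbb Eh_0(T,y)$, which is $1$-Lipschitz. By Lemma 7.2, it is overwhelmingly likely that
$$h(T,y)=\min_{|x-y|\le C_0T}\{f(x)+w_T(y-x)\}+O(T^{3/5}). \tag{7.1}$$

To identify $w_T$, take product Bernoulli initial data of density $(1-\sigma)/2$, with $\sigma\in[-1,1]$ and $f(0)=0$. This law is stationary for the ASEP, so $\mathbb Eh(T,0)=(1-\sigma^2)T/2$. It is overwhelmingly likely that $|f(x)-\sigma x|\le T^{3/5}$ for $|x|\le C_0T$.

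Take expectations in (7.1). The exceptional event is negligible, because both sides have $L^2$ norm $O(T)$. Uniformly in $\sigma$, we obtain
$$\min_{|y|\le C_0T}\{w_T(y)-\sigma y\}=\tfrac12(1-\sigma^2)T+O(T^{3/5}). \tag{7.2}$$
Optimizing over $\sigma$ gives $w_T(y)\ge Tw(y/T)-CT^{3/5}$ for $|y|\le C_0T$.

Let $y_\sigma$ be a minimizer in (7.2). The lower bound just proved implies
$$w(y_\sigma/T)-\ell_\sigma(y_\sigma/T)\le CT^{-2/5}.$$
On $[-1,1]$ we have $w(v)-\ell_\sigma(v)=(v-\sigma)^2/2$, and this difference is nondecreasing in $|v|$ outside that interval. So if $|\sigma|\le1-C'T^{-1/5}$ with $C'$ large, then $|y_\sigma-\sigma T|\le CT^{4/5}$.

At these points (7.2) gives $w_T(y_\sigma)\le Tw(y_\sigma/T)+CT^{3/5}$. They are $O(T^{4/5})$-dense in $[-T,T]$. Since $w_T$ is $1$-Lipschitz and $w(v)=|v|$ for $|v|\ge1$, we conclude that
$$w_T(y)=Tw(y/T)+O(T^{4/5})\qquad(|y|\le C_0T).$$

Insert this in (7.1) and take a union bound over $y$. Since $T^{4/5}=o(T^{5/6})$, this proves assertion 2. The same estimate applies to the solutions started from $f^-$ and $f^+$. These are the solutions $h^<$ and $h^\ge$ of Lemma 7.1 with $x_0=0$. That lemma, with $m=\lceil\log^2T\rceil$, gives assertion 3. Assertion 1 is finite speed of propagation. ∎

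## References

[ACG] A. Aggarwal, I. Corwin, P. Ghosal. The ASEP speed process. *Adv. Math.* 422 (2023).

[ACH] A. Aggarwal, I. Corwin, M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.

[BD] A. Bufetov, A. Dordzhiev. Second-class particle in ASEP. Rarefaction fan. arXiv:2611.23191.

[BS] M. Balázs, T. Seppäläinen. Fluctuation bounds for the asymmetric simple exclusion process. *ALEA* 6 (2009).

[DJLS] B. Derrida, S. Janowsky, J. Lebowitz, E. Speer. Exact solution of the totally asymmetric simple exclusion process: shock profiles. *J. Stat. Phys.* 73 (1993).

[DLS] B. Derrida, J. Lebowitz, E. Speer. Shock profiles for the asymmetric simple exclusion process in one dimension. *J. Stat. Phys.* 89 (1997).

[DS] S. Das, C. Serio. Convergence to stationary measures for the half-space log-gamma polymer. arXiv:2402.16834.

[DSC] P. Diaconis, L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. *Ann. Appl. Probab.* 6 (1996).

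[DSY] S. Das, E. Sorensen, Z. Yang. Invariant measures for half-space geometric LPP: classification and the one force–one solution principle. arXiv:2605.22787.

[F86] P. A. Ferrari. The simple exclusion process as seen from a tagged particle. *Ann. Probab.* 14 (1986).

[F92] P. A. Ferrari. Shock fluctuations in asymmetric simple exclusion. *Probab. Theory Related Fields* 91 (1992).

[FFK] P. A. Ferrari, L. R. G. Fontes, Y. Kohayakawa. Invariant measures for a two-species asymmetric process. *J. Stat. Phys.* 76 (1994).

[FGM] P. A. Ferrari, P. Gonçalves, J. B. Martin. Collision probabilities in the rarefaction fan of asymmetric exclusion processes. *Ann. Inst. H. Poincaré Probab. Statist.* 45 (2009).

[FKS] P. A. Ferrari, C. Kipnis, E. Saada. Microscopic structure of travelling waves in the asymmetric simple exclusion process. *Ann. Probab.* 19 (1991).

[HS] R. Holley, D. Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. *Comm. Math. Phys.* 55 (1977).

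[K] E. Kosygina. The behavior of the specific entropy in the hydrodynamic scaling limit. *Ann. Probab.* 29 (2001).

[L76] T. M. Liggett. Coupling the simple exclusion process. *Ann. Probab.* 4 (1976).

[L99] T. M. Liggett. *Stochastic Interacting Systems: Contact, Voter and Exclusion Processes.* Springer, 1999.

[M] J. B. Martin. Stationary distributions of the multi-type ASEP. *Electron. J. Probab.* 25 (2020).

[Mo] T. S. Mountford. A coupling of infinite particle systems. *J. Math. Kyoto Univ.* 35 (1995).

[MSZ] J. B. Martin, A. Sly, L. Zhang. Convergence of the environment seen from geodesics in exponential last-passage percolation. arXiv:2106.05242.

[PEM] S. Prolhac, M. R. Evans, K. Mallick. The matrix product solution of the multispecies partially asymmetric exclusion process. *J. Phys. A* 42 (2009).

[R] F. Rezakhanlou. Microscopic structure of shocks in one conservation laws. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 12 (1995).

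[RV] A. F. Ramírez, S. R. S. Varadhan. Relative entropy and mixing properties of interacting particle systems. *J. Math. Kyoto Univ.* 36 (1996).

[S] T. Seppäläinen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. *Ann. Probab.* 27 (1999).
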